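\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
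\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\pr}{pr}

\title{The Andr\'e--Pink--Zannier conjecture in characteristic $p$\\ for arbitrary Newton polygon and monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Zariski closure of an arbitrary subset of a prime-to-$p$ Hecke orbit in the special fibre of a Shimura variety of Hodge type. The base point may have any Newton polygon and any monodromy. If it has no constant part, every irreducible component of the closure is Tate-linear and is stable under the Hecke correspondences of its own monodromy group. In general there is one further factor, defined over $\Fpbar$; we bound its dimension and show that it does occur. We also treat isogenies of degree divisible by $p$.
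\end{abstract}

\section{Introduction}

In a complex Shimura variety, the Andr\'e--Pink--Zannier conjecture predicts that the irreducible components of the Zariski closure of any subset of a Hecke orbit are weakly special. Richard--Yafaev \cite{RY} proved it for Shimura varieties of abelian type. Lam--Shankar \cite{LS} proved an analogue in characteristic $p$. They consider a simple Shimura variety of Hodge type and an \emph{ordinary} point over $\overline{\F_p(t)}$ whose geometric monodromy is \emph{Zariski dense in $G^{\mathrm{der}}$}. They show that every infinite subset of its prime-to-$p$ Hecke orbit is dense in a union of connected components. They expect that the monodromy hypothesis can be dropped, and that the statement fails for points over $\Fpbar$.

In this article we drop both the ordinariness and the monodromy hypothesis. Let $k=\Fpbar$ and let $L\supset k$ be any algebraically closed field. Let $\Ag$ be the moduli space over $k$ of principally polarized abelian varieties with full level structure of some level $n\geq 3$ prime to $p$. Let $\Sh$ be the special fibre over $k$ of the integral model, obtained by normalization in a Siegel model, of a Shimura variety of Hodge type with group $G$. It comes with a finite map $\Sh\to\Ag$. We make no assumption on $p$ or on $G$.

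We first say what takes the place of weakly special subvarieties. A prime-to-$p$ Hecke orbit lies in a central leaf. The Igusa variety above a leaf carries an action of a unipotent formal group $U$, which is simply transitive on formal neighbourhoods. Frobenius-stable Lie subalgebras $\fb$ of its Dieudonn\'e module define \emph{Tate-linear} subgroups $U_\fb$. In the ordinary case these correspond to the subtori of the Serre--Tate torus. We recall this in \S\ref{ss:igusa}. For a semisimple group $N$ over $\Ql$, we write $N(\Ql)^+$ for the subgroup generated by the unipotent elements.

\begin{defn}\label{def:hom}
Let $V$ be an irreducible closed subvariety of a central leaf in $\mathcal A_{g,L}$. Let $N_\ell$ be the identity component of the algebraic $\ell$-adic monodromy group of its smooth locus. We call $V$ \emph{homogeneous} if both of the following hold.
\begin{enumerate}
\item For every $\ell\ne p$, an irreducible component of the preimage of $V$ in the tower of $\ell$-power levels is stable under the Hecke action of $N_\ell(\Ql)^+$.
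\item $V$ is Tate-linear: a lift of $V$ to the Igusa variety is stable under a subgroup $U_\fb$ of dimension $\dim V$.
\end{enumerate}
For a subvariety of $\Sh_L$, these conditions refer to its image in $\mathcal A_{g,L}$.
\end{defn}

Over $\mathbb C$, condition (1) characterizes the weakly special subvarieties. Next we measure how much of a point is constant.

\begin{defn}\label{def:delta}
Let $x\in\Sh(L)$ be defined over a finitely generated field $L_0$ with constant field $\F_q$, and fix $\ell\neq p$. Let $E_x\subset\Lie G^{\mathrm{der}}\otimes\Ql$ be the subspace of vectors fixed by an open subgroup of the Galois group of $L_0k$. After enlarging $L_0$, the $q$-Frobenius acts on $E_x$, with algebraic eigenvalues. Fix a $p$-adic valuation $v$ on these numbers with $v(q)=1$, and call the $v(\alpha)$ the slopes. We define $\delta(x)$ to be the sum of the positive slopes, with multiplicity.
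\end{defn}

The number $\delta(x)$ is constant on prime-to-$p$ Hecke orbits, and our results hold for any choice of $\ell$ and $v$. We have $\delta(x)=0$ if $x$ has big monodromy, because then $E_x=0$. We also have $\delta(x)=0$ if $A_x$ has no simple factor of Albert type IV, because by Zarhin's theorem the connected centre of the arithmetic monodromy group then consists of scalars. At the other extreme, for $x\in\Ag(k)$ the number $\delta(x)$ is the dimension of the central leaf of $x$.

\begin{theorem}\label{thm:main}
Let $x\in\Sh(L)$ be any point, and let $\Sigma$ be any subset of its prime-to-$p$ Hecke orbit. Let $V$ be an irreducible component of the Zariski closure of $\Sigma$ in the Newton stratum of $x$.
\begin{enumerate}
\item If $\delta(x)\le 1$, then $V$ is homogeneous.
\item If $\delta(x)\geq 1$, then a lift of $V$ to the Igusa variety is stable under a Tate-linear subgroup whose orbits have codimension at most $\delta(x)-1$ in $V$.
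\end{enumerate}
\end{theorem}

The hypothesis in (1) cannot be removed. Example \ref{ex:const} gives a subset of the Hecke orbit of an ordinary $k$-point whose closure is not homogeneous, which confirms the second expectation of \cite{LS}.

We deduce Theorem \ref{thm:main} from a structure theorem that allows isogenies of any degree. For a smooth connected $k$-variety $X$ mapping to a product of leaves, let $\fg_X$ be the Lie algebra of its geometric overconvergent monodromy group. Let $X^{/z}\subset U$ be its germ at a point $z$. An ideal $\fa\subset\fg_X$ is \emph{rational} if all Frobenius elements have characteristic polynomials in $\Q[t]$ on it. A rational ideal has $\ell$-adic counterparts $\fa_\ell$ and defines a Tate-linear subgroup $U_\fa$. The dimension $d(\fa)$ of $U_\fa$ is the sum of the positive slopes on $\fa$. In each Newton stratum we work with the leaf $\cC$ fixed in \S\ref{ss:igusa}; every other leaf is related to it by a finite correspondence.

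\begin{theorem}\label{thm:structure}
Let $x\in\cC(L)$, and let $B\subset\cC$ be the smooth locus of the Zariski closure of $x$ over $k$. Let $V\subset\cC_L$ be an irreducible closed subvariety with a Zariski dense set $\Sigma$ of points whose abelian varieties are isogenous to $A_x$.

Then there are $r\geq1$ and a smooth connected $k$-subvariety $W\subset\cC\times B^r$ dominating $B^r$, such that $V$ is a component of the closure of the image in $\cC_L$ of the fibre over $x$ of one of the projections $W\to B$. Moreover, there is a decomposition into rational ideals
\[
\fg_W=\fn_1\oplus\fn_0\oplus\fm_1\oplus\dots\oplus\fm_r ,
\]
in which the $e$-th projection to $\fg_B$ is an isomorphism on $\fm_e$ and zero on the other summands, with the following properties.
\begin{enumerate}
\item At every $z=(v,b_1,\dots,b_r)\in W(k)$ we have
\[
W^{/z}=U_{\fn_1}\times Y_z\times B^{/b_1}\times\dots\times B^{/b_r}\ \subset\ U_{\fn_1}\times U_{\fn_0}\times U_{\fm_1}\times\dots\times U_{\fm_r}.
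\]
For a Zariski dense set of $z$, each factor is the germ of an algebraic subvariety of $W$.
\item For every $\ell\neq p$, a component of $W$ in the $\ell$-adic tower is stable under $N(\Ql)^+$, where $\Lie N=\fn_{1,\ell}$.
\item The ideal $\fn_{0,\ell}$ commutes with the geometric monodromy algebra of each point in a Zariski dense subset of $\Sigma$.
\item If the isogenies have degree prime to $p$, one can take $r=1$.
\end{enumerate}
\end{theorem}

So, locally, $V$ is a product of a homogeneous factor, a constant factor, $r-1$ copies of $B$, and a point. The copies of $B$ come from Frobenius: the points $x^{(q^a)}$ are all isogenous to $x$, and they are dense in $B_L$. Nothing is lost by working in a leaf. By Oort's product structure \cite{Oort}, the remaining directions of a Newton stratum are filled by isogenies, so they impose no condition.

We do not address whether homogeneous subvarieties lift to characteristic zero. On the ordinary locus this is the subject of Chai's Tate-linear conjecture; see \cite{JiangI,JiangII} for known cases.

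\subsection{An application: finiteness and Jacobians}

Let $d(x)$ be the minimum of $d(\fa)$ over the nonzero rational ideals $\fa$ of the geometric monodromy algebra of $x$, with $d(x)=\infty$ if there is no such ideal.

\begin{corollary}\label{cor:finite}
Let $x\in\Sh(L)$ have $\delta(x)=0$. A subvariety of $\Sh_L$ of dimension less than $d(x)$ contains only finitely many points of the prime-to-$p$ Hecke orbit of $x$. In particular, if $x\in\Ag(L)$ with $g\geq2$, $\delta(x)=0$ and $d(x)>3g-3$, then the orbit contains only finitely many Jacobians.
\end{corollary}

Suppose that $G^{\mathrm{ad}}$ is $\Q$-simple, that the level is hyperspecial at $p>2$, and that $x$ has big monodromy. Frobenius elements are conjugate to elements of $G(\Q)$ by \cite[Cor.~2.3.1]{Kisin}, so $\Lie G^{\mathrm{der}}$ has no proper nonzero rational ideal. Hence $d(x)=\langle2\rho,\nu\rangle$, where $\nu$ is the Newton cocharacter, and this is the dimension of the central leaf of $x$ in $\Sh$. For ordinary $x$ it equals $\dim\Sh$, and we recover the theorem of \cite{LS}.

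\subsection{Outline of proof of Theorem \ref{thm:structure}}
Take $r=1$ for simplicity, so that $W$ is a model of $V$ over $B$.
\begin{enumerate}
\item Each point of $\Sigma$ spreads out to a subvariety of $W$. Its germs are the images of the germs of $B$ under a homomorphism of unipotent groups.
\item We take a $p$-adic limit $\theta$ of these homomorphisms. Then $\theta$ lifts germs of $B$ to $W$ at \emph{every} point, and so do the conjugates of $\theta$ under monodromy.
\item If two conjugates differ, every germ of $W$ contains a one-parameter subgroup. Using Frobenius tori and the rigidity theorem of Chai--Oort, we obtain a dense family of algebraic subvarieties that are stable under unipotent subgroups of $\Sp_{2g}(\Ql)$, for one fixed $\ell$.
\item An $\ell$-adic limit shows that $W$ itself is stable under a simple factor of its monodromy group. A second use of rigidity shows that $W$ is stable under the corresponding Tate-linear group.
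\item On the remaining factor $\fn_0$, the map $\theta$ commutes with monodromy, and this forces it to vanish.
\end{enumerate}
Off the ordinary locus, step 3 may produce only a small part of a unipotent radical. This is why we pass through the prime $\ell$.

\subsection{Prior and related work}
The closest earlier work is \cite{LS}. From it we take the idea of combining Chebotarev's theorem, points with large Frobenius torus, and rigidity. The case where $\Sigma$ is a whole orbit is the Hecke orbit conjecture, proved by Chai, Chai--Oort, van Hoften \cite{vH} and D'Addezio--van Hoften \cite{DvH}. We rely on the local results of \cite{CO} and \cite{DvH}, and Lemma \ref{lem:back} adapts the monodromy arguments of Chai and \cite{vH}. Jiang \cite{JiangI,JiangII} studies unlikely intersections on the ordinary locus by spreading out formal subtori. Grammatica \cite{Gr} shows that Tate-linearity in a leaf propagates from one point to all points.

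The shape of Theorem \ref{thm:structure} is that of the Mordell--Lang theorems of Hrushovski \cite{Hr} and Moosa--Scanlon \cite{MS}. Step 2 is in the spirit of Abramovich--Voloch \cite{AV}. Limits of unipotent subgroups, as in step 4, are familiar from homogeneous dynamics.

\subsection{Organization of the paper}
Section 2 collects the facts we need about Igusa varieties, monodromy and Frobenius tori. Section 3 relates Tate-linear symmetry to Hecke symmetry. Section 4 proves Theorem \ref{thm:structure}. Section 5 proves Theorem \ref{thm:main} and Corollary \ref{cor:finite}, and gives the example.

\section{Setup}

A sequence of points in an irreducible variety is \emph{generic} if every proper closed subset contains only finitely many of its terms. We enlarge finite fields of definition whenever convenient.

\subsection{Igusa varieties}\label{ss:igusa}
Fix a symmetric Newton polygon of height $2g$. Choose a principally polarized $p$-divisible group $\X=\bigoplus\X_\lambda$ over $\F_q$ with this polygon, such that the Frobenius endomorphism $\varpi$ acts on the isoclinic summand $\X_\lambda$ as $q^\lambda\in p^{\Z}$. Let $J$ be the group of self-quasi-isogenies of $\X_k$ that respect the polarization up to a scalar, and put $\Gamma=J\cap\Aut(\X_k)$. Let $\cC\subset\Ag$ be the central leaf of $\X$. It is smooth, and closed in its Newton stratum \cite{Oort}. Let $\Ig$ be the moduli space of points of $\cC$ together with a trivialization of the $p$-divisible group.

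Let $\D$ be the rational Dieudonn\'e module of $\X_k$. The \emph{slope $\lambda$ part} of $\mathfrak{sp}(\D)$ is the part on which $\Ad(\varpi)$ acts as $q^\lambda$. Subalgebras of $\mathfrak{sp}(\D)$, and homomorphisms between them, are always understood to respect the structure of isocrystal. For a subalgebra $\fa$, put $\fa_{>0}=\bigoplus_{\lambda>0}\fa_\lambda$ and $d(\fa)=\sum_{\lambda>0}\lambda\dim\fa_\lambda$. We use the following facts from \cite[\S\S4.2--4.3]{CS} and \cite[\S\S4--5]{DvH}. For Siegel varieties they hold for all $p$.

\begin{enumerate}
\item[(I1)] $\Ig$ is a perfect scheme and a pro-\'etale $\Gamma$-torsor over the perfection of $\cC$. It carries an action of $J\ltimes U$, where $U$ is the formal group of polarized self-quasi-isogenies of $\X$ that are trivial modulo the nilradical. This action commutes with prime-to-$p$ Hecke correspondences, and $\varpi$ induces the $q$-Frobenius $F$ of $\cC$. For any other central leaf in $\mathcal A_{g,L}$ with the same polygon, $\Ig_L$ is likewise a torsor over its perfection, under a compact open subgroup of $J$.
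\item[(I2)] Two $R$-points of $\Ig$ that agree modulo a nil ideal differ by a unique element of $U(R)$ that is trivial modulo this ideal.
\item[(I3)] The logarithm identifies $U$, as a formal scheme, with the universal cover of a connected $p$-divisible group with isocrystal $\mathfrak{sp}(\D)_{>0}$. Each subalgebra $\fa$ defines a subgroup $U_\fa\cong\operatorname{Spf}k[[t_1^{1/p^\infty},\dots,t_{d(\fa)}^{1/p^\infty}]]$, functorially in $\fa_{>0}$. For $\tilde z\in\Ig(k)$ above $z$, the image of $U_\fa\tilde z$ in the completion of $\cC$ at $z$ is a smooth closed formal subscheme of dimension $d(\fa)$.
\end{enumerate}

Let $\cO$ be the valuation ring of the completed algebraic closure of $k((t))$. The orbit map at $\tilde z$ identifies $U(\cO)$ with the $\cO$-points of the completion of $\cC$ at $z$. Reduced closed formal subschemes of this completion are determined by their $\cO$-points, and we call the resulting subsets of $U(\cO)$ \emph{closed}. We usually write $U_\fa$ for $U_\fa(\cO)$. All of this also applies to the powers $\cC^m$, which map to leaves in $\mathcal A_{gm}$.

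\begin{theorem}[Chai--Oort {\cite[Thm.~5.1]{CO}}; see {\cite[\S1.3]{DvH}}]\label{thm:rigid}
Let $\Theta\subset\Gamma$ be a closed subgroup normalizing $\fa$, such that the representation of $\Lie\Theta$ on $\fa_{>0}$ has no trivial subquotient. Then every irreducible component of a $\Theta$-stable closed subset of $U_\fa$ is of the form $U_\fb$.
\end{theorem}

Let $X$ be a smooth connected $k$-variety with a morphism to $\cC^m$. We fix a connected component $\tilde X$ of its pullback to $\Ig^m$, and let $\Gamma_X\subset\Gamma^m$ be the stabilizer of $\tilde X$. For $\tilde z\in\tilde X(k)$, the \emph{germ} $X^{/\tilde z}$ is the set of $u\in U(\cO)^m$ such that $u\tilde z$ comes from an $\cO$-point of $\tilde X$ centred at $\tilde z$. We write $X^{/z}$ when the lift does not matter.

\begin{lemma}\label{lem:spread}
Let $W\subset\cC^m$ be smooth, connected and locally closed. If $U_\fa\subset W^{/\tilde z}$ for points $\tilde z\in\tilde W(k)$ whose images are dense in $W$, then $U_\fa$ preserves $\tilde W$.
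\end{lemma}
\begin{proof}
The scheme $\tilde W$ is reduced, irreducible and integral over $W$, so these points are dense in $\tilde W$. Pull back a local equation of $W$ along $U_\fa\times\tilde W\to\cC^m$. The result is a series in the $t_i^{1/p^\infty}$ whose coefficients are functions on an open subset of $\tilde W$. These coefficients vanish at the given points, hence identically.
\end{proof}

\subsection{Monodromy}
Let $\mathcal D$ be the overconvergent $F$-isocrystal of the abelian scheme on $X$. A point $\tilde z\in\tilde X(k)$ identifies its fibre with $\D^m$. Let $\fg_X\subset\mathfrak{sp}(\D)^m$ be the Lie algebra of the monodromy group of the underlying overconvergent isocrystal. It is semisimple \cite{Pal,DA20}.

The algebra $\fg_X$ does not depend on $\tilde z$. Indeed, it is the fibre of a direct summand of $\End(\mathcal D)$, and morphisms between constant $F$-isocrystals on the connected perfect scheme $\tilde X$ are constant. A morphism $X'\to X$, with compatible lifts, gives an inclusion $\fg_{X'}\subset\fg_X$. This is an equality if the morphism is dominant. We put $\fu_X=(\fg_X)_{>0}$ and $U_X=U_{\fg_X}$.

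\begin{proposition}\label{prop:mono}
\begin{enumerate}
\item The Zariski closure of $\Gamma_X$ is contained in the monodromy group, and its Lie algebra is the slope zero part of $\fg_X$.
\item For every $\tilde z\in\tilde X(k)$, the group $U_X$ is the smallest Tate-linear subgroup containing $X^{/\tilde z}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By D'Addezio's parabolicity theorem \cite[Thm.~1.1.1]{DA23}, the convergent monodromy group is the stabilizer of the slope filtration in the overconvergent one. Its Levi factor is therefore the monodromy group of the graded object. By Crew's theorem on unit-root $F$-isocrystals \cite{Crew}, this is the Zariski closure of $\Gamma_X$. This proves (1).

Let $u\in X^{/\tilde z}$. The images of $u\tilde z$ and $\tilde z$ in $X$ agree modulo some proper principal ideal $I$ of $\cO$. So the pullback of $\mathcal D$ to $\cO/I$ has two trivializations, which differ by $u$. Every horizontal Frobenius-invariant tensor of $\mathcal D$ is given by the same constant tensor in both, and so it is fixed by $u$. The $F$-isocrystal $\mathcal D$ is semisimple, so these tensors cut out its Tannakian group. That group is reductive, with derived Lie algebra $\fg_X$, and its centre has slope zero. Hence $u\in U_X$.

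Conversely, suppose that $X^{/\tilde z}\subset U_\fb$ with $\fb\subset\fu_X$. By \cite[Thm.~II]{DvH}, the monodromy group of $\mathcal D$ on the completion of $X$ at $z$ is the unipotent radical of the convergent monodromy group, so it has dimension $\dim\fu_X$. By the upper bound stated in \cite[\S1.3]{DvH}, the monodromy algebra on the Tate-linear subscheme attached to $\fb$ embeds in $\fb$. Hence $\fb=\fu_X$.
\end{proof}

\subsection{Frobenius tori}
Descend $X$ to a finite field. Let $H_p$ and $H_\ell$, for $\ell\neq p$, be the arithmetic monodromy groups of $\mathcal D$ and of the $\ell$-adic Tate module. They are reductive, and their derived Lie algebras are the geometric monodromy algebras $\fg_X$ and $\fg_{X,\ell}$. The geometric $\ell$-adic monodromy group $\Pi_X$ has Lie algebra $\fg_{X,\ell}$, so it contains an open subgroup of $H_\ell^{\mathrm{der}}(\Ql)$.

Because $n\geq3$, the Frobenius eigenvalues at a closed point generate a torsion-free group. It follows that $H_p$ and $H_\ell$ are connected. It also follows that the Frobenius $\pi_z$ of a point $z\in X(k)$ generates a $\Q$-torus $T_z\subset\End^0(A_z)^\times$. The character group of $T_z$ is the group generated by the eigenvalues of $\pi_z$.

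We call $z$ \emph{maximal} if $T_z$ is a maximal torus of $H_\ell$. This is independent of $\ell$, including $\ell=p$ \cite[\S4.2]{DA20}. By a theorem of Serre, it holds whenever $\pi_z$ lies in a certain dense Zariski open subset of $H_\ell$ \cite[\S5]{Chin}. Given a maximal torus $T$ of $H_\ell$, the conjugates of its regular elements form an $\ell$-adically open set. This set meets the arithmetic monodromy in a Zariski dense subset of $H_\ell$. Chebotarev's theorem therefore gives:
\begin{equation}\label{eq:cheb}
\text{the maximal points $z$ with $T_z\otimes\Ql$ conjugate to $T$ are Zariski dense in $X$.}
\end{equation}

\begin{lemma}\label{lem:roots}
Let $z$ be a maximal point of $X$.
\begin{enumerate}
\item The root data of $H_p$ and of $H_\ell$ with respect to $T_z$ coincide, and they are stable under $\Gal_\Q$. We write $\Phi_X$ for the set of roots.
\item Every Galois orbit in $\Phi_X$ contains a root of positive slope.
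\item The rational ideals $\fa\subset\fg_X$ correspond to the Galois-stable unions $\Phi_\fa$ of irreducible components of $\Phi_X$. The ideal $\fa_\ell$ with the same roots has the same Frobenius polynomials as $\fa$ at every closed point.
\item Let $\mathcal N$ be a rational ideal, or the $F$-isocrystal of a factor of the abelian scheme, and let $X'\to X$ be a morphism. The kernel of the action of $\fg_{X'}$ on $\mathcal N$ is a rational ideal, and its $\ell$-adic counterpart is the $\ell$-adic kernel. If it contains $\fu_{X'}$, it is all of $\fg_{X'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every isomorphism $\iota\colon\overline\Q_p\to\overline\Q_\ell$, each irreducible object of the tensor category generated by $\mathcal D$ has an irreducible $\ell$-adic $\iota$-companion \cite{AE}. By Chebotarev's theorem, this gives a bijection between the irreducible representations of $H_p$ and of $H_\ell$ that matches Frobenius polynomials via $\iota$. Since $\iota$ is arbitrary, the sets of irreducible characters in $\Z[X^*(T_z)]$ coincide and are Galois-stable.

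These characters determine the roots. Namely, the roots are the differences of adjacent weights along the edges of the weight polytopes of irreducible representations with regular highest weight. The coroots are then determined by the trace form of $\mathcal D$, which is Galois-invariant. This proves (1).

An ideal with Galois-stable set of roots has the same companion $\fa_\ell$ for all $\iota$. Conversely, an ideal with rational Frobenius polynomial at $z$ has a Galois-stable set of roots. This proves (3).

For a root $\beta$, the number $\beta(\pi_z)$ is a unit away from $p$, has absolute value $1$ at every complex place, and is not a root of unity. By Kronecker's theorem and the product formula, one of its conjugates has positive $p$-adic valuation. This proves (2).

For (4), work at a maximal point of $X'$. The roots of the kernel are those whose coroots are orthogonal to all weights of $\mathcal N$. This condition is Galois-invariant and independent of $\ell$. The last assertion follows from (2).
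\end{proof}

\subsection{Hecke correspondences}\label{ss:hecke}
Let $W\subset\cC^m$ be smooth, connected and locally closed, with closure $\overline W$. Fix $\ell\neq p$. The group $\Sp_{2g}(\Ql)^m$ acts on the tower of $\ell$-power levels over $\cC^m$. Let $W_\infty$ be an irreducible component of the preimage of $\overline W$ in this tower. The monodromy group $\Pi_W$ is an open subgroup of $\Stab(W_\infty)$. In particular, $\Stab(W_\infty)$ normalizes $\fg_{W,\ell}$.

Let $z\in W(k)$ be maximal, and let $y\in W_\infty$ lie above $z$. For a rational ideal $\fa$, the coroots of $\fa$ generate a $\Q$-subtorus $D_\fa\subset T_z$. We put $D=D_{\fg_W}$. The torus $D$ preserves the polarization, so $D(\mathbb R)$ is compact. Let $\Delta\subset D(\Q)$ be the group of $\ell$-power quasi-isogenies that preserve the level structure away from $\ell$. Then $\Delta\cap D_\fa$ is a cocompact lattice in $D_\fa(\Ql)$.

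As Hecke operators, the elements of $\Delta$ fix $y$. They therefore act on the henselization of $\cC^m$ at $z$, and on germs this action is conjugation on $U$.

Let $\fa'$ be the ideal complementary to $\fa$. Choose an endomorphism $\epsilon$ of $A_z$ that is an integer multiple of an element of $D_{\fa'}(\Q)$ on which no root of $\fa'$ takes the value $1$. By the Serre--Tate theorem, $\epsilon$ extends to the $\cO$-point $u\tilde z$ if and only if $u$ commutes with $\epsilon$. The scheme of endomorphisms is unramified over $W$. So the locus where $\epsilon$ extends is a closed subscheme $P_\fa$ of the henselization of $W$ at $z$, and by Proposition \ref{prop:mono}(2),
\begin{equation}\label{eq:slice}
P_\fa^{/z}=W^{/z}\cap U_\fa .
\end{equation}

\begin{lemma}\label{lem:germ}
Let $\Delta'\subset\Delta$ be a subgroup on which every root of $\fa$ has infinite image. Let $Y$ be an irreducible component of a $\Delta'$-stable reduced closed subscheme of $P_\fa$. Then $Y$ is smooth and $Y^{/z}=U_Y$. Moreover, $z$ is maximal for $Y$, and $\Phi_Y$ is a Galois-stable subset of $\Phi_\fa$.
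\end{lemma}
Here the monodromy of $Y$ means that of a smooth connected variety with henselization $Y$.
\begin{proof}
A finite index subgroup of $\Delta'$ preserves $Y$. The completion of $Y$ is irreducible, because its local ring is an excellent henselian domain. Apply Theorem \ref{thm:rigid} to the $p$-adic closure of this subgroup. We get $Y^{/z}=U_\fb$ with $\fb\subset\fa_{>0}$. So $Y$ is smooth, and $\fb=\fu_Y$ by Proposition \ref{prop:mono}(2). The arithmetic monodromy group of $Y$ lies in that of $W$ and contains $T_z$, so $z$ is maximal for $Y$. Every Galois orbit in $\Phi_Y$ contains a root of $\fu_Y\subset\fa$ by Lemma \ref{lem:roots}(2). Hence $\Phi_Y\subset\Phi_\fa$.
\end{proof}

We will also use a theorem of Tits and Prasad \cite{Pr}. If $N$ is almost simple over $\Ql$, then every open unbounded subgroup of $N(\Ql)$ contains $N(\Ql)^+$.

\section{Stability under Hecke}

\begin{setup}
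Let $W\subset\cC^m$ be as in \S\ref{ss:hecke}. We call a rational ideal $\fa\subset\fg_W$ \emph{stable} if $U_\fa$ preserves $\tilde W$. A sum of stable ideals is stable.
\end{setup}

The main result of this section is the following.

\begin{theorem}\label{thm:hecke}
Let $\fa\subset\fg_W$ be a rational ideal.
\begin{enumerate}
\item Suppose that $\fa$ is stable. Then $N(\Ql)^+\subset\Stab(W_\infty)$ for every $\ell\neq p$, where $N\subset H_\ell$ is the connected subgroup with Lie algebra $\fa_\ell$.
\item Suppose that for every $z\in W(k)$ there is an element $c\neq1$ of $U_\fa$ all of whose positive powers lie in $W^{/z}$. Then $\fa$ contains a nonzero stable ideal.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:hecke}(1)]
By \eqref{eq:cheb}, there is a maximal point $z$ such that $T_z$ contains a maximal $\Ql$-split torus of $H_\ell$. We have $U_W=U_\fa\times U_{\fa'}$. The torus $D_\fa$ normalizes the first factor and centralizes the second. As $W^{/z}$ is stable under multiplication by $U_\fa$, it is also stable under conjugation by $\Delta\cap D_\fa$. Hence $\Delta\cap D_\fa\subset\Stab(W_\infty)$.

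Let $N'$ be an isotropic almost simple factor of $N$. The group $\Stab(W_\infty)\cap N'(\Ql)$ is open. It is normalized by a cocompact subgroup of $D_\fa(\Ql)$, so it is unbounded. It therefore contains $N'(\Ql)^+$.
\end{proof}

For the rest of the section, we fix a prime $\ell\nmid pn$ that splits the Frobenius torus of some maximal point. Then $H_\ell$ is split. We call a maximal point $z$ \emph{split} if $T_z$ splits over $\Ql$. By \eqref{eq:cheb}, the split points are Zariski dense. Part (2) of the theorem will follow from three lemmas.

\subsection{From one-parameter subgroups to Hecke correspondences}

\begin{lemma}\label{lem:torus}
Under the hypothesis of Theorem \ref{thm:hecke}(2), for every $z\in W(k)$ there is a nonzero $T_z$-stable subalgebra $\fb\subset\fa_{>0}$ with $U_\fb\subset W^{/z}$.
\end{lemma}
\begin{proof}
Put $Z=W^{/z}\cap U_\fa$. Suppose that $W$ and $z$ are defined over $\F_{q^s}$. Then $\pi_z=\rho\varpi^s$ with $\rho\in\Gamma^m$, and $F^s$ acts on the germ at $z$ as conjugation by $\pi_z$. Frobenius is bijective on $\cO$-points, so $\pi_zZ\pi_z^{-1}=Z$.

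Write $\log c=\xi=\sum\xi_\lambda$ according to slopes, and let $\lambda$ be the largest slope with $\xi_\lambda\neq0$. For all positive integers $a$ and $b$, the set $Z$ contains
\[
\exp\bigl(a\,q^{sb\lambda}\Ad(\pi_z^{-b})\,\xi\bigr).
\]
Let $b$ run through the factorials. Then $\rho^b\to1$, and these elements converge to $\exp(a\xi_\lambda)$. Hence $\exp(\Z_p\xi_\lambda)\subset Z$.

Fix a sufficiently divisible integer $M>0$. Let $\Theta\subset\Gamma^m$ be the group of automorphisms that act on each $\X_\mu$ as $t^{M(\mu-1/2)}$, for $t\in\Z_p^\times$. Such an element acts on the slope $\lambda$ part of $\fa$ as $t^{M\lambda}$, and it commutes with $\pi_z$. So the closed set
\[
Z'=\bigcap_{h\in\Theta}hZh^{-1}
\]
contains $\exp(\xi_\lambda)\neq1$, and it is stable under $\Theta$ and $\pi_z^{\pm1}$. By Theorem \ref{thm:rigid}, it has a component $U_\fb$ with $\fb\ne0$. A power of $\pi_z$ preserves $\fb$, and every power of $\pi_z$ is Zariski dense in $T_z$.
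\end{proof}

\begin{lemma}\label{lem:forward}
Under the same hypothesis, $\Stab(W_\infty)$ contains $N(\Ql)^+$ for some almost simple normal subgroup $N\subset H_\ell$ with $\Lie N\subset\fa_\ell$.
\end{lemma}
\begin{proof}
Let $z$ be a split point, and let $y\in W_\infty$ lie above it. Every root is unbounded on $\Delta\subset D(\Ql)$. The intersection of the $\Delta$-translates of $P_\fa$ is $\Delta$-stable. By \eqref{eq:slice}, its germ contains the group $U_\fb$ of Lemma \ref{lem:torus}. So it has a component $Y$ of positive dimension. By Lemma \ref{lem:germ}, there is a root $\beta\in\Phi_Y\subset\Phi_\fa$. Let $\eta\in\fa_\ell$ be a root vector for $\beta$.

Let $Y_\infty\subset W_\infty$ be the closure of the lift of $Y$ through $y$. Its stabilizer contains $\Pi_Y$, and hence $\exp(\ell^a\Z_\ell\eta)$ for large $a$. It also contains a finite index subgroup of $\Delta$. Conjugating the first group by the second, we see that it contains $\exp(\Ql\eta)$. In particular, $y\exp(t\eta)\in W_\infty$ for all $t\in\Ql$.

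Now take a generic sequence of split points $z_i$, with lifts $y_i$ and root vectors $\eta_i$ of norm $1$. After passing to a subsequence, all the $\eta_i$ lie in one simple ideal $\Lie N$ of $\fa_\ell$, and they converge to a nilpotent element $\eta\neq0$. Fix $t\in\Ql$. For large $i$ we have $\exp(-t\eta_i)\exp(t\eta)\in\Pi_W$, and so $y_i\exp(t\eta)\in W_\infty$. These $y_i$ are dense in $W_\infty$. Hence $\exp(t\eta)\in\Stab(W_\infty)$ for all $t$. Thus $\Stab(W_\infty)\cap N(\Ql)$ is open and unbounded, and it contains $N(\Ql)^+$.
\end{proof}

\subsection{From Hecke correspondences to Tate-linear subgroups}

\begin{lemma}\label{lem:back}
Let $N$ be an almost simple normal subgroup of $H_\ell$ with $N(\Ql)^+\subset\Stab(W_\infty)$. Let $\fa$ be the smallest rational ideal with $\Lie N\subset\fa_\ell$. Then $\fa$ is stable.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:spread}, it suffices to prove that $U_\fa\subset W^{/z}$ for every split point $z$. Let $y$, $\epsilon$ and $P_\fa$ be as in \S\ref{ss:hecke}.

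Put $\Delta'=\Delta\cap N(\Ql)^+\Pi_W$. This is a cocompact lattice in an open subgroup of $D(\Ql)$ that contains $\beta^\vee(\Ql^\times)$ for each root $\beta$ of $N$. So the roots of $N$ have infinite image on $\Delta'$. As $\Delta'\subset D(\Q)$, the same holds for their Galois conjugates, which are all the roots of $\fa$. The group $\Delta'$ preserves $W_\infty$ and commutes with $\epsilon$, so it preserves $P_\fa$.

Let $Y$ be an irreducible component of $P_\fa$. By Lemma \ref{lem:germ}, we have $Y^{/z}=U_Y$, and $\Phi_Y\subset\Phi_\fa$ is Galois-stable. It remains to show that $\Phi_Y$ contains all roots of $N$. For then $\Phi_Y=\Phi_\fa$, and $U_\fa=Y^{/z}\subset W^{/z}$.

Let $\mathcal E\to\overline W$ be the scheme of endomorphisms with the same Rosati norm as $\epsilon$. It is of finite type. The normalization $W'_\infty$ of $W_\infty$ is a $\Pi_W$-torsor over the normalization of $\overline W$. On each irreducible component of $\mathcal E\times_{\overline W}W'_\infty$, the $\ell$-adic realization of the endomorphism is a constant matrix. Let $\mathcal Y$ be the set of components on which this matrix is $\epsilon$.

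Let $\Pi'$ be the centralizer of $\epsilon$ in $\Pi_W$. Then $\mathcal Y$ consists of finitely many $\Pi'$-orbits. Since $N$ commutes with $\epsilon$, the group $Q=N(\Ql)^+\Pi'$ acts on $\mathcal Y$. Our $Y$ is a branch at $y$ of some $Y_\infty\in\mathcal Y$. The stabilizer $Q_Y$ of $Y_\infty$ is therefore cocompact in $Q$, and so its image in $N^{\mathrm{ad}}(\Ql)$ is cocompact.

The group $Q_Y$ normalizes $\fg_{Y,\ell}$, and hence the semisimple algebra $\mathfrak y=\fg_{Y,\ell}\cap\Lie N$. The roots of $\mathfrak y$ are the roots of $N$ that lie in $\Phi_Y$. The normalizer of $\mathfrak y$ in the split group $N^{\mathrm{ad}}$ is reductive. Being cocompact, it contains a Borel subgroup \cite[Prop.~9.3]{BT}. So it is all of $N^{\mathrm{ad}}$, and $\mathfrak y$ is either $0$ or $\Lie N$.

Suppose that $\mathfrak y=0$. Then $\Phi_Y$ is empty, by Galois stability, and so $Y$ is a point. In this case $Q_Y$ fixes $y$, so it consists of self-quasi-isogenies of $A_z$. These commute with $T_z$. The image of $Q_Y$ in $N^{\mathrm{ad}}$ then lies in a maximal torus, and it is not cocompact. This contradiction shows that $\mathfrak y=\Lie N$.
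\end{proof}

Lemmas \ref{lem:forward} and \ref{lem:back} together prove Theorem \ref{thm:hecke}(2). \qed

\section{Tate-linearity and proof of Theorem \ref{thm:structure}}

An isogeny out of $A_x$ to a point of $\cC$ is determined by its prime-to-$p$ kernel and an element of $\End(\X_k)$. So the points of $\Sigma$ are algebraic over $k(x)$, and we may assume that $L=\overline{k(x)}$. This field is countable, so we can choose a generic sequence $x_i\in\Sigma$ in $V$. We pass to subsequences freely. We may assume that $B$ is defined over $\F_q$ and has an $\F_q$-point.

\subsection{The variety $W$}
Let $\cV\subset\cC\times B$ be the smooth locus of the closure of $V\times\{x\}$ over $k$. For large $i$, the point $(x_i,x)$ spreads out to a smooth subvariety of $\cV$ that is generically finite over $B$. Its monodromy algebra is the image of a section
\[
s_i\colon\fg_B\to\fg_\cV,\qquad s_i(\xi)=(\Ad(\gamma_i)\xi,\xi),
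\]
where $\gamma_i\in\End^0(\X_k)^\times$ is induced by the isogeny. The section $s_i$ is well defined up to conjugation by $\Gamma_\cV$. We use a $\Gamma$-invariant norm on $\mathfrak{sp}(\D)$ for which the slope decomposition is orthogonal.

Let $\fj$ be a minimal Frobenius-stable ideal of $\fg_\cV$, with projection $\pr_\fj$. We may assume that $\pr_\fj s_i|_{\fu_B}$ is either zero for all $i$ or nonzero for all $i$. In the second case we call $\fj$ \emph{active}. The operator $\Ad(\varpi)$ is strictly contracting on $\fu_B$. So for active $\fj$ there are integers $a_{i,\fj}$ such that the norm of
\[
\pr_\fj s_i\circ\Ad(\varpi^{-a_{i,\fj}})|_{\fu_B}
\]
is bounded away from $0$ and $\infty$.

We group the sequences $(a_{i,\fj})_i$, together with the zero sequence, according to whether their differences are bounded. After passing to a subsequence, we obtain sequences $a_{i,1},\dots,a_{i,r}$ with three properties. One of them is zero. We have $a_{i,e+1}-a_{i,e}\to+\infty$. For each active $\fj$, there is a unique $e$ with $a_{i,\fj}-a_{i,e}$ bounded; we call this $e$ the \emph{level} of $\fj$.

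\begin{lemma}\label{lem:r1}
If the isogenies have degree prime to $p$, then $r=1$.
\end{lemma}
\begin{proof}
In this case $\gamma_i\in\Aut(\X_k)$, so the $s_i$ are bounded. We must show that, for active $\fj$, the maps $\psi_i=\pr_\fj s_i$ do not tend to $0$ on $\fu_B$ along any subsequence. If they did, they would tend to $0$ on the ideal $\fg'$ generated by $\fu_B$. As $\fg'=[\fg',\fg']$, there is a constant $\kappa$ such that $\|\psi\|\le\kappa\|\psi\|^2$ for all Lie algebra homomorphisms $\psi$ from $\fg'$ to $\fg_\cV$. Hence $\psi_i|_{\fg'}=0$ for large $i$, a contradiction.
\end{proof}

Consider the points
\[
w_i=(x_i,F^{a_{i,1}}x,\dots,F^{a_{i,r}}x)\in(\cC\times B^r)(L).
\]
After passing to a subsequence, they form a generic sequence in an irreducible $k$-variety. Let $W$ be a smooth dense open subset of this variety that maps into $\cV$. The map $W\to\cV$ is dominant, so $W$ is related to $V$ as in the theorem.

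The map $W\to B^r$ is also dominant. To see this, take a nonzero function on $B^r$ and expand it at a diagonal $\F_q$-point, in $r$ copies $t^{(1)},\dots,t^{(r)}$ of a system of local coordinates $t$. Substitute $t^{(e)}=t^{q^{a_{i,e}-a_{i,1}}}$. Consider the monomials whose degrees in $t^{(r)},\dots,t^{(1)}$ are lexicographically minimal. For large $i$, they remain distinct after the substitution, and they have smaller degree than all the others. So the function does not vanish at $w_i$.

Hence $\fg_W$ surjects onto $\fg_B^r$, and we can write
\[
\fg_W=\fn\oplus\fm_1\oplus\dots\oplus\fm_r ,
\]
where $\fn$ is the kernel. These ideals are rational by Lemma \ref{lem:roots}(4). Write $\pr_e$ for the $e$-th projection to $B$, and let $\sigma_e\colon\fg_B\to\fm_e$ be the inverse of the induced isomorphism. The surjection $\fg_W\to\fg_\cV$ is injective on $\fn$, so we may speak of active ideals of $\fn$ and of their levels. Let $\fn_1$ be the largest stable ideal contained in $\fn$, and write $\fn=\fn_1\oplus\fn_0$. Part (2) of Theorem \ref{thm:structure} is now Theorem \ref{thm:hecke}(1), and part (4) is Lemma \ref{lem:r1}.

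Let $B_i\subset W$ be the closure of $w_i$ over $k$. Each projection $B_i\to B$ is generically finite. Choose $z_i\in B_i(k)$ in the open set where $B_i$ is smooth and each projection is \'etale up to a universal homeomorphism. We may arrange that the $z_i$ form a generic sequence in $W$. Choose lifts $\tilde z_i\in\tilde W$, and let $\theta_{i,e}\colon\fu_B\to\fu_{B_i}\subset\fu_W$ be the inverse of $\pr_e$. By Proposition \ref{prop:mono}(2),
\begin{equation}\label{eq:graph}
\theta_{i,e}\bigl(B^{/\pr_e\tilde z_i}\bigr)=B_i^{/\tilde z_i}\subset W^{/\tilde z_i}.
\end{equation}
The map $\pr_{e'}\theta_{i,e}$ is conjugation by an element of $\Gamma\varpi^{a_{i,e'}-a_{i,e}}$. The components of $\theta_{i,e}$ therefore behave as follows as $i\to\infty$.
\begin{itemize}
\item The component in $\fm_e$ is $\sigma_e$, and the components in $\fm_{e'}$ with $e'>e$ tend to $0$.
\item The component in an ideal of $\fn$ of level $e$ is bounded away from $0$ and $\infty$.
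\item The component in an ideal of $\fn$ of level greater than $e$ tends to $0$, and the component in an inactive ideal is $0$.
\end{itemize}

\subsection{Passing to the limit}
Let $\theta\colon\fu_B\to\fu_W$ be a homomorphism. We say that $\theta$ \emph{lifts germs along $\pr_e$} if, for all $\tilde z\in\tilde W(k)$, $w\in W^{/\tilde z}$ and $b\in B^{/\pr_e\tilde z}$, we have
\[
\theta\bigl(b\cdot\pr_e(w)^{-1}\bigr)\cdot w\in W^{/\tilde z}.
\]

\begin{lemma}\label{lem:limit}
Let $\theta_i\colon\fu_B\to\fu_W$ be homomorphisms converging to $\theta$, such that $\theta_i(B^{/\pr_e\tilde z_i})\subset W^{/\tilde z_i}$ for all $i$. Then $\theta$ lifts germs along $\pr_e$.
\end{lemma}
\begin{proof}
Let $\Spec R\subset\tilde W$ be an affine open set lying over an open subset of $B$ with \'etale coordinates $t_1,\dots,t_d$. Let $\tilde w\in\tilde W(R)$ be the tautological point. Let $\hat R$ be the $(\tau_1,\dots,\tau_d)$-adic completion of $R[\tau_1^{1/p^\infty},\dots,\tau_d^{1/p^\infty}]$.

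Adding $\tau_j$ to the coordinate $t_j$ deforms $\pr_e\tilde w$ to an $\hat R$-point of $\tilde B$. By (I2), this point is $u\cdot\pr_e\tilde w$ for a unique $u\in U(\hat R)$. At each $k$-point $\tilde z$ of $\Spec R$, the element $u$ parametrizes $B^{/\pr_e\tilde z}\subset U_B$. As $R$ is reduced, it follows that $u\in U_B(\hat R)$.

Let $f$ be a local equation of $W$, and put
\[
f_i=f\bigl(\theta_i(u)\tilde w\bigr),\qquad f_\infty=f\bigl(\theta(u)\tilde w\bigr)\qquad\text{in }\hat R.
\]
The differences $\theta_i-\theta$ tend to $0$ in a finite-dimensional $\Q_p$-space of morphisms of isocrystals. So $\log\theta_i(u)\to\log\theta(u)$ in the $\tau$-adic topology, and hence $f_i\to f_\infty$. Each coefficient of $f_\infty$ thus equals the corresponding coefficient of $f_i$ for all large $i$. By hypothesis, the coefficients of $f_i$ vanish at $\tilde z_i$. The sequence $z_i$ is generic, so $f_\infty=0$.

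Now let $\tilde z\in\Spec R$, and let $w$ and $b$ be given. Map $R$ to $\cO$ by the point $w\tilde z$. Send $\tau_j$ to the difference of the $t_j$-coordinates of $b\cdot\pr_e\tilde z$ and $\pr_e(w\tilde z)$. Then $u$ specializes to $b\cdot\pr_e(w)^{-1}$, and the vanishing of all the $f_\infty$ is the assertion.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $\phi\colon\fu_B\to(\fn_0)_{>0}$ be a homomorphism such that $\theta=\sigma_e+\phi$ lifts germs along $\pr_e$. Then $\phi=0$.
\end{lemma}
\begin{proof}
Let $h\in\Gamma_W$. It preserves $\tilde W$, and it preserves every ideal of $\fg_W$ because $H_p$ is connected. So the conjugate
\[
\theta^h=\Ad(h)\circ\theta\circ\Ad(\pr_eh)^{-1}=\sigma_e+\phi^h
\]
also lifts germs along $\pr_e$.

Take $\tilde z\in\tilde W(k)$ and $b\in B^{/\pr_e\tilde z}$, and put
\[
c=\theta^h(b)^{-1}\theta(b)=\phi^h(b)^{-1}\phi(b)\in U_{\fn_0}.
\]
Suppose that $w\in W^{/\tilde z}$ has $\pr_e(w)=1$. Lifting by $\theta$ from $1$ to $b$ gives $\theta(b)w\in W^{/\tilde z}$. Lifting by $\theta^h$ from $b$ back to $1$ then gives $cw\in W^{/\tilde z}$, and again $\pr_e(cw)=1$. Starting from $w=1$, we see that all positive powers of $c$ lie in $W^{/\tilde z}$.

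The ideal $\fn_0$ contains no nonzero stable ideal. By Theorem \ref{thm:hecke}(2), there is therefore a point $\tilde z$ at which $c=1$ for all $h$ and $b$. This means that $B^{/\pr_e\tilde z}$ lies in the Tate-linear subgroup attached to the subalgebra $\ker(\phi^h-\phi)$. By Proposition \ref{prop:mono}(2), we get $\phi^h=\phi$ for all $h$.

By Proposition \ref{prop:mono}(1), the map $\phi$ is then equivariant for the slope zero part of $\fg_W$. Since $\fn_0$ is semisimple, its slope grading is the adjoint action of an element of $\fn_0$ of slope zero. This element acts as zero on $\fu_B$ and invertibly on $(\fn_0)_{>0}$. Hence $\phi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
We prove the following two statements by induction on $e$:
\begin{enumerate}
\item[(a$_e$)] $\fn_0$ contains no ideal of level $e$;
\item[(b$_e$)] $\sigma_e$ lifts germs along $\pr_e$.
\end{enumerate}

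Assume that they hold for all $e'<e$. Take a point of a germ $W^{/\tilde z}\subset U_{\fn_1}\times U_{\fn_0}\times\prod U_{\fm_{e'}}$. It stays in the germ if we replace its $U_{\fn_1}$-component by $1$, because $\fn_1$ is stable. By (b$_{e'}$) with $b=1$, the same is true of its $U_{\fm_{e'}}$-component for each $e'<e$.

Let $\theta_i$ be the projection of $\theta_{i,e}$ to $\fn_0\oplus\fm_e\oplus\dots\oplus\fm_r$. By \eqref{eq:graph} and the previous paragraph, we have $\theta_i(B^{/\pr_e\tilde z_i})\subset W^{/\tilde z_i}$. By (a$_{e'}$) for $e'<e$, the $\theta_i$ are bounded. So a subsequence converges to $\sigma_e+\phi$, where $\phi$ takes values in $\fn_0$ and has nonzero projection to every ideal of $\fn_0$ of level $e$. Lemmas \ref{lem:limit} and \ref{lem:zero} show that $\sigma_e+\phi$ lifts germs and that $\phi=0$. This proves (a$_e$) and (b$_e$).

The stability of $\fn_1$ and the statements (b$_e$) give the product decomposition in part (1), with $Y_z=W^{/z}\cap U_{\fn_0}$. At maximal points, each factor is algebraic by \eqref{eq:slice}.

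By the statements (a$_e$), no ideal of $\fn_0$ is active. So $\fu_{B_i}$ acts trivially on $\fn_0$. By Lemma \ref{lem:roots}(4), the algebra $\fg_{B_i,\ell}$ acts trivially on $\fn_{0,\ell}$. This is part (3). \qed

\section{Function field formulation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Reduction to the leaf $\cC$.} The image of the Hecke orbit of $x$ lies in one central leaf $\cC'\subset\mathcal A_{g,L}$. By (I1), the perfection of $\cC'$ is $\Ig_L/\Gamma'$ for a compact open subgroup $\Gamma'\subset J$. So $\Ig_L/(\Gamma\cap\Gamma')$ is a finite \'etale correspondence between the perfections of $\cC'$ and $\cC_L$. It is compatible with prime-to-$p$ Hecke correspondences and with $\ell$-adic Tate modules.

Lift $x$ to $\Ig_L$, and lift each point of $\Sigma\cap V$ by transporting this trivialization along a prime-to-$p$ isogeny. Take a component of the closure of the lifts in the correspondence that maps onto the image of $V$. Its image in $\cC_L$ is a subvariety $V'$ with a dense set of points in the prime-to-$p$ Hecke orbit of a point $x'$. The varieties $V$ and $V'$ have the same dimension, the same connected monodromy groups, and a common lift to $\Ig_L$. Groups of the form $N(\Ql)^+$ have no proper subgroup of finite index, so condition (1) of Definition \ref{def:hom} passes from $V'$ to $V$.

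Apply Theorem \ref{thm:structure} to $V'$ and $x'$, with $r=1$, and keep the notation of Section 4. Then $V'$ is a component of the geometric generic fibre of $\overline W\to\overline B$. We shrink $W$ so that all nonempty fibres of $W\to B$ have pure dimension $\dim V$.

\emph{The monodromy algebra of $V$ is $\fn_\ell$.} Choose a finite extension of $k(x')$ over which $V'$ and one of its smooth points $x_i$ are defined. The fundamental group of the smooth locus over this field is generated by the geometric fundamental group, which is normal, and the Galois group of $x_i$. Hence $\fg_{W,\ell}$ is the sum of the monodromy algebra of $V'$ and $\fg_{B_i,\ell}$. The first summand lies in $\fn_\ell$, and the second meets $\fn_\ell$ trivially. The claim follows.

\emph{The constant factor.} Since $V\subset\Sh_L$, the claim gives $\fn_{0,\ell}\subset\Lie G^{\mathrm{der}}\otimes\Ql$. By Theorem \ref{thm:structure}(3), the ideal $\fn_{0,\ell}$ is a Frobenius-stable subspace of $E_y$ for some $y\in\Sigma$. By Lemma \ref{lem:roots}(3), its positive slopes add up to $d(\fn_0)$. Therefore
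\begin{equation}\label{eq:delta}
d(\fn_0)\le\delta(y)=\delta(x).
\end{equation}

The germ at $z$ of the fibre of $W\to B$ is $U_{\fn_1}\times Y_z\subset U_\fn$. If $\fn_0=0$, this gives $\dim V=d(\fn_1)$. Suppose that $\fn_0\neq0$. Then $U_{\fn_0}\ne1$ by Lemma \ref{lem:roots}(2), and so $Y_z\neq\{1\}$ by Proposition \ref{prop:mono}(2). Hence $\dim V>d(\fn_1)$. On the other hand, $\dim V=d(\fn)$ would make all these germs equal to $U_\fn$. Then $\fn$ would be stable by Lemma \ref{lem:spread}, contrary to the choice of $\fn_1$. Thus, when $\fn_0\neq0$,
\[
0<\dim V-d(\fn_1)<d(\fn_0)\le\delta(x).
\]

\emph{Conclusion.} The group $U_{\fn_1}$ preserves $\tilde W$ and acts trivially on the second coordinate. So it preserves a lift of $V'$ to $\Ig_L$. This proves part (2). If $\delta(x)\le1$, the inequalities above force $\fn_0=0$. Then $\dim V=d(\fn_1)$, and $V$ is Tate-linear.

It remains to check condition (1) of Definition \ref{def:hom} when $\fn_0=0$. By Theorem \ref{thm:structure}(2), the group $N_\ell(\Ql)^+$ preserves $W_\infty$. It acts trivially on the second coordinate, so it preserves the fibre of $W_\infty$ over a lift of $x'$. The irreducible components of this fibre form finitely many orbits under $\ker(\Pi_W\to\Pi_B)$. The stabilizer of each component is open in this kernel, because both have Lie algebra $\fn_\ell$. So there are finitely many components, and $N_\ell(\Ql)^+$ preserves each of them. One of them lies over $V'$.
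\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
If a subvariety contains infinitely many points of the orbit, then its closure contains a component $V$ as in Theorem \ref{thm:main} with $\dim V>0$. With notation as above, we have $\dim V=d(\fn)$.

The projection $\fg_{B_i}\to\fn$ is nonzero. Otherwise, the argument for \eqref{eq:delta} would give $d(\fn)\le\delta(x)=0$. By Lemma \ref{lem:roots}(4), the ideal $\fa$ complementary to its kernel is rational and nonzero. It embeds in $\fn$ compatibly with slopes. Hence $\dim V\geq d(\fa)\geq d(x)$. The last assertion follows because the Torelli locus has dimension $3g-3$.
\end{proof}

We finish by showing that the constant factor does occur. The use of additive structure on $j$-invariants is suggested by \cite{ST}.

\begin{example}\label{ex:const}
Let $E/\F_q$ be an ordinary elliptic curve with Frobenius $\pi$. Let $K=\Q(\pi)$ have discriminant $d_K$, and let $x=E^5\in\mathcal A_5(k)$.

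Suppose that $E_1,\dots,E_4$ are isogenous to $E$. Then $E_1\times\dots\times E_4\times E$, with a suitable level structure, lies in the prime-to-$p$ Hecke orbit of $x$. Indeed, choose isogenies $E\to E_i$ of degrees $d_i$ prime to $p$. The Hermitian forms $\langle d_1,d_2,d_3,d_4,1\rangle$ and $d_1d_2d_3d_4\langle1,1,1,1,1\rangle$ over $K$ are positive definite and have the same discriminant, so they are isometric. Both are unimodular at the split prime $p$. By weak approximation, the isometry can be taken to be integral at $p$.

Let $I_m\subset\F_{q^m}$ be the set of $j$-invariants of curves isogenous to $E$ over $\F_{q^m}$. Let $f_m=|\pi^m-\bar\pi^m|/\sqrt{|d_K|}$ be the conductor of $\Z[\pi^m]$. By Deuring's theorem and the class number formula for orders,
\[
\#I_m=\sum_{f\mid f_m}h(f^2d_K)\ \gg\ f_m\prod_{\substack{\ell\mid f_m\\ \ell\text{ inert in }K}}\Bigl(1+\frac1\ell\Bigr).
\]
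Any finite set of inert primes divides $f_m$ for all $m$ in some subgroup of $\Z$. As $\pi/\bar\pi$ is not a root of unity, this subgroup contains positive $m$ with $|\pi^m-\bar\pi^m|\geq q^{m/2}$. The product over all inert primes diverges, so $\#I_m/q^{m/2}$ is unbounded.

By Cauchy--Schwarz, the equation $j_1+j_2=j_3+j_4$ has at least $(\#I_m)^4/q^m$ solutions in $I_m^4$. This number is not $O((\#I_m)^2)$. A fixed subvariety of dimension at most $2$ contains only $O((\#I_m)^2)$ points of $I_m^4$. So the solutions are Zariski dense in the hyperplane $j_1+j_2=j_3+j_4$.

We obtain a threefold $V\subset\mathcal A_5$ that contains a dense subset of the Hecke orbit of $x$. The hyperplane dominates each pair of coordinates, so by Goursat's lemma the monodromy algebra of $V$ is $\mathfrak{sl}_2^4$. Hence $U_V$ has dimension $4$, and $V$ is not Tate-linear by Proposition \ref{prop:mono}(2).
\end{example}

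\end{document}
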